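\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\pp}{\mathfrak p}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Non-realizability of some hyperbolic manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every $g\ge3$ there is a genus $g$ surface bundle over a closed hyperbolic manifold with no topological flat structure. We also prove that mapping class groups of large genus, including many big ones, contain a closed hyperbolic manifold group which has no realization by homeomorphisms. Thus a group needs neither torsion nor a subgroup $\Z^2$ to be non-realizable. Finally, we prove that the generalized Nielsen realization problem is undecidable: for large $g$, no algorithm decides which finitely generated subgroups of $\Mod(S_g)$ are realizable.
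\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the generalized Nielsen realization problem for negatively curved groups. Let $X$ be a connected oriented surface and let
\[
p_X:\Homeo^+(X)\to\Mod(X)
\]
be the projection to its mapping class group. A homomorphism $\rho:G\to\Mod(X)$ {\it lifts} if $\rho=p_X\circ\tilde\rho$ for some homomorphism $\tilde\rho$. A subgroup of $\Mod(X)$ is {\it realizable} if its inclusion lifts. The problem asks which homomorphisms lift \cite[Problem 1.1]{MT}, or in geometric terms, which surface bundles are flat. We write $S_g$ for the closed surface of genus $g$.

Free subgroups are realizable, and so are finite subgroups of $\Mod(S_g)$ by Kerckhoff \cite{Ker}. Morita \cite{Mor} proved that for large $g$ the whole group $\Mod(S_g)$ is not realizable by $C^2$ diffeomorphisms. Bestvina--Church--Souto \cite{BCS} proved that the point-pushing subgroup is not realizable by diffeomorphisms fixing the marked point. For homeomorphisms, the first negative answer is Markovic's theorem \cite{Mar} on $\Mod(S_g)$. It was extended to all $g\ge2$ by Markovic--\v Sari\'c \cite{MS} and reproved by Chen \cite{Chen} and Chen--Salter \cite{CS}. Chen \cite{Chen} also treated braid groups, and Chen--He \cite{CH} treated several big mapping class groups.

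These arguments for homeomorphisms all work with centralizers, either of finite order elements or of Dehn twists. To our knowledge, every subgroup that they show to be non-realizable has torsion or contains $\Z^2$. They say nothing about a torsion-free hyperbolic group, where centralizers of nontrivial elements are cyclic.

\subsection{Statement of results}
Our first theorem concerns bundles over manifolds of constant curvature $-1$.

\begin{thm}\label{bundle}
For every $g\ge3$, there is a smooth $S_g$-bundle over a closed arithmetic hyperbolic manifold which has no topological flat structure.
\end{thm}

The monodromy in Theorem \ref{bundle} is not injective. In larger genus we obtain subgroups. Let $\Mod_c(X)$ be the group of compactly supported homeomorphisms of $X$ modulo compactly supported isotopy.

\begin{thm}\label{subgroup}
There are a closed hyperbolic manifold $M$ and an integer $g_0$ with the following properties. Let $X$ be a surface without boundary whose genus is at least $g_0$.
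\begin{enumerate}
\item If $X$ has finite genus, then $\Mod(X)$ has a subgroup isomorphic to $\pi_1(M)$ which is not realizable.
\item In any genus, $\Mod_c(X)$ has a subgroup isomorphic to $\pi_1(M)$ which is not realizable by compactly supported homeomorphisms.
\end{enumerate}
\end{thm}

Examples in (1) include $S_g$ and $S_g$ minus a Cantor set. The same construction shows that the realization problem has no algorithmic solution.

\begin{thm}\label{undecidable}
Fix $g\ge g_0$. There is no algorithm which, given finitely many words in the generators of $\Mod(S_g)$, decides whether the subgroup that they generate is realizable.
\end{thm}

The dimension of our hyperbolic manifolds is not controlled. We do not settle whether a surface bundle over a surface can fail to be flat.

To prove these theorems, we replace commutation by a comparison of growth rates. Let $N$ be a finitely generated normal subgroup of $G$, let $t\in G$ and let $\lambda\ge1$. We say that $t$ has {\it growth at most $\lambda$ on $N$} if for every $n\in N$ there is a constant $C$ with
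\[
|t^jnt^{-j}|\le C\lambda^{|j|}\qquad\text{for all }j\in\Z,
\]
where $|\cdot|$ is a word length on $N$. We call a matrix {\it $\lambda$-hyperbolic} if it has no eigenvalue with modulus in $[\lambda^{-1},\lambda]$.

\begin{thm}\label{rigid}
Let a countable group $G$ act by orientation preserving homeomorphisms on $S=S_g$, $g\ge2$, preserving no isotopy class of essential multicurves. Let $N$ be a finitely generated normal subgroup which acts trivially on $H_1(S)$. Suppose that some $t\in G$ has growth at most $\lambda$ on $N$ and is $\lambda$-hyperbolic on $H_1(S)$. Then there are an action of $G/N$ on $S$ and a $G$-equivariant map $\pi:S\to S$, homotopic to the identity, from the given action to this one.
\end{thm}

Under these hypotheses, a homomorphism $G\to G/N\to\Mod(S)$ lifts only if $G/N\to\Mod(S)$ lifts. We apply this to a Rips construction in which $G$ is a retract of a closed hyperbolic manifold group.

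When $N$ is central, Theorem \ref{rigid} is essentially the mechanism of \cite{Mar} and \cite{Chen}. Our proof uses Franks' semiconjugacy \cite{Fra} and a compactness argument in place of Markovic's minimal decomposition. Related comparisons of growth rates appear in \cite{AGX,BKKT}. The group-theoretic part adapts constructions of Rips \cite{Rips}, Wise \cite{Wise}, Kapovich \cite{Kap}, Desgroseilliers--Haglund \cite{DH} and Bergeron--Haglund--Wise \cite{BHW}. Bridson \cite{Bri} earlier combined the Rips construction with right-angled Artin groups to show that other decision problems about subgroups of mapping class groups are unsolvable.

\subsection{Organization of the paper}
Section \ref{sec_geom} recalls the relation to flat bundles and the non-realizability results that we quote. We prove Theorem \ref{rigid} in Section \ref{sec_dec}. Section \ref{sec_rips} contains the Rips construction. We prove Theorems \ref{bundle}, \ref{subgroup} and \ref{undecidable} in Section \ref{sec_proofs}.

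\section{Geometric interpretation}\label{sec_geom}
Let $g\ge2$ and let $M$ be a closed manifold. By Earle--Eells \cite{EE}, every homomorphism $\rho:\pi_1(M)\to\Mod(S_g)$ is the monodromy of a smooth $S_g$-bundle over $M$. A {\it topological flat structure} on the bundle is an isomorphism with $(\widetilde M\times S_g)/\pi_1(M)$ for some action of $\pi_1(M)$ on $S_g$ by homeomorphisms. Such an action is a lift of $\rho$. Hence the bundle is not flat as soon as $\rho$ fails to lift over one subgroup of $\pi_1(M)$.

Let $S_{0,7,1}$ be the sphere with a marked set of seven points and one further marked point. We use the following result; see also \cite{Mar,MS} for (1).

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.2]{Chen}}]\label{known}
\leavevmode
\begin{enumerate}
\item The map $p_{S_g}$ has no section for $g\ge2$.
\item The map $\Homeo^+(S_{0,7,1})\to\Mod(S_{0,7,1})$ has no section.
\end{enumerate}
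\end{thm}

For a compact surface $Y$ with boundary, $\Mod(Y)$ denotes the mapping class group fixing $\partial Y$ pointwise. In genus at least $3$ with at most one boundary component, the mapping class group is finitely presented and perfect. For this and other standard facts on mapping class groups, see \cite{FM}.

\section{Invariant decompositions}\label{sec_dec}
In this section, $S$ is a closed surface of genus at least $2$, and $G$ is a countable group acting on $S$ by orientation preserving homeomorphisms. We fix a finitely generated normal subgroup $N$ and an element $t$ with growth at most $\lambda$ on $N$. We also fix a nonzero torsion-free quotient $L$ of the $G$-module $H_1(S;\Z)$, and we assume:
\begin{equation}\label{standing}
N\text{ acts trivially on }L,\text{ and }t\text{ acts on }L\text{ by a $\lambda$-hyperbolic matrix }A.
\end{equation}
Let $L_\R=L\otimes\R$ and let $J$ be the torus $L_\R/L$.

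\subsection{An invariant map to a torus}
\begin{lemma}\label{franks}
There is a continuous map $h:S\to J$ which induces the projection $H_1(S;\Z)\to L$, such that $h\circ n-h$ is constant for every $n\in N$.
\end{lemma}
\begin{proof}
We first recall Franks' construction. Let $h_0:S\to J$ induce the projection. The map $h_0\circ t-Ah_0$ is null-homotopic, so it lifts to $e:S\to L_\R$. Write $e=e^++e^-$ according to the expanding and contracting subspaces of $A$. The series
\[
u=\sum_{j\ge0}A^{-j-1}e^+\circ t^j-\sum_{j\ge1}A^{j-1}e^-\circ t^{-j}
\]
converges uniformly, and $Au-u\circ t=e$. Therefore $h=h_0+u$ satisfies $h\circ t=Ah$.

For $n\in N$, the map $h\circ n-h$ lifts to a map $c(n):S\to L_\R$, which is unique up to a constant. Let $\|c\|$ denote the diameter of the image of $c$. Up to constants,
\[
c(nn')=c(n)\circ n'+c(n'),\qquad c(t^jnt^{-j})=A^jc(n)\circ t^{-j}.
\]
Since $N$ is finitely generated, the first identity gives $\|c(n)\|\le C_0|n|$. The second then gives $\|A^jc(n)\|\le C_0C\lambda^{|j|}$ for all $j\in\Z$. But for every nonzero $v\in L_\R$, the sequence $\lambda^{-|j|}A^jv$, $j\in\Z$, is unbounded. Hence $\|c(n)\|=0$.
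\end{proof}

Give the compact group $J^G$ a translation invariant metric and define
\[
\phi:S\to J^G,\qquad \phi(p)=(h(gp))_{g\in G}.
\]
The group $G$ permutes the fibers of $\phi$. Since $N$ is normal, $\phi\circ n-\phi$ is constant for $n\in N$. In particular,
\begin{equation}\label{diam}
\operatorname{diam}\phi(nC)=\operatorname{diam}\phi(C)\qquad\text{for all }n\in N,\ C\subset S.
\end{equation}
Let $\mathcal D$ be the set of connected components of fibers of $\phi$. It is a $G$-invariant partition of $S$ into continua, that is, compact connected sets.

\begin{lemma}\label{small}
Let $\psi$ be a continuous map from $S$ to a metric space. Let $\mathcal U$ be a family of open sets such that every component of a fiber of $\psi$ lies in a member of $\mathcal U$. Then there are $\epsilon>0$ and a finite subfamily such that every continuum $C$ with $\operatorname{diam}\psi(C)<\epsilon$ lies in a member of this subfamily.
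\end{lemma}
\begin{proof}
The space of continua in $S$ is compact in the Hausdorff metric, and $\operatorname{diam}\psi(C)$ is a continuous function on it. Its zero set is covered by finitely many of the open sets $\{C:C\subset U\}$, $U\in\mathcal U$. Outside their union, the function has a positive lower bound.
\end{proof}

\subsection{The subsurface carried by a continuum}
For $K\in\mathcal D$, choose compact connected subsurfaces $P_i$ with $P_{i+1}\subset\operatorname{int}P_i$ and $\bigcap P_i=K$. Let $\hat P_i$ be the union of $P_i$ with all discs in $S$ bounded by components of $\partial P_i$. The sets $\hat P_i$ decrease, and each is a disc or an incompressible subsurface. Thus their isotopy class is eventually constant. We denote it by $P(K)$. It does not depend on the choices.

\begin{lemma}\label{multi}
For $K\in\mathcal D$, the map $H_1(P(K))\to L$ is zero. The essential boundary curves of all the subsurfaces $P(K)$ form a $G$-invariant isotopy class of multicurves $\mathcal M$, possibly empty.
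\end{lemma}
\begin{proof}
The map $h$ is constant on $K$, so it is null-homotopic on $P_i$ for large $i$. This proves the first claim. Distinct elements of $\mathcal D$ have disjoint neighborhoods, so any two of the curves have intersection number zero. Invariance follows from the invariance of $\mathcal D$.
\end{proof}

\subsection{The proof of Theorem \ref{rigid}}
Take $L=H_1(S;\Z)$. By hypothesis, $\mathcal M$ is empty. By Lemma \ref{multi}, $P(K)\ne S$. Hence $P(K)$ is a disc for every $K\in\mathcal D$. Put $\hat K=\bigcap\hat P_i$. This set is {\it cellular}: it is the intersection of a sequence of closed discs, each in the interior of the previous one. Its complement $U_K$ is the only component of $S\setminus K$ that is not contained in a disc. In particular, $\emptyset\ne\partial\hat K\subset K$, so $\hat K$ determines $K$.

\para{Step 1: a cellular decomposition}
For distinct $K,K'\in\mathcal D$, the sets $\hat K$ and $\hat K'$ are nested or disjoint. Indeed, if $K'\subset\hat K$, then $U_K$ misses $K'$, so $U_K\subset U_{K'}$ and $\hat K'\subset\hat K$. The case $K\subset\hat K'$ is symmetric. In the remaining case, $K'\subset U_K$ and $K\subset U_{K'}$. Then the connected set $\hat K$ misses $K'$ and meets $U_{K'}$, so it lies in $U_{K'}$.

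Next, let $K_j$ be a sequence in $\mathcal D$. A subsequence converges to a continuum on which $\phi$ is constant, and this continuum lies in some $K\in\mathcal D$. Each disc $\hat P_i$ around $K$ then contains $K_j$, and hence $\hat K_j$, for large $j$. Therefore every limit point of the sets $\hat K_j$ along the subsequence lies in $\hat K$.

This has two consequences. First, every chain of sets $\hat K$ has an upper bound, as we see by choosing an increasing sequence in the chain whose union is dense in the union of the chain. So each $\hat K$ lies in a maximal one. Second, the maximal sets $\hat K$ form an upper semi-continuous decomposition of $S$.

By Moore's theorem \cite[Theorem 2.1]{Mar}, an upper semi-continuous decomposition into cellular sets is the set of fibers of a surjection $\pi:S\to S$ homotopic to the identity. Our decomposition is $G$-invariant. So there is an action $g\mapsto g'$ with $g'\pi=\pi g$, and $g'$ is homotopic to $g$. It remains to show that $n'$ is the identity for $n\in N$.

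\para{Step 2: the map $\phi$ descends}
Let $Z$ be the union of those $K\in\mathcal D$ for which $\hat K$ is maximal. We claim that $Z$ is closed. Suppose that $p_j\in Z$ converges to a point $p$ of a maximal set $\hat K$. If infinitely many $p_j$ lie in $K$, then $p\in K$. Otherwise $p_j\notin\hat K$ for large $j$, and so $p\in\partial\hat K\subset K$. This proves the claim.

Thus $\pi|_Z:Z\to S$ is a surjection of compact spaces whose fibers are elements of $\mathcal D$. There is therefore a continuous map $\phi':S\to J^G$ with $\phi'\pi=\phi$ on $Z$. Since $\pi|_Z$ has connected fibers, the preimage in $Z$ of a continuum $C$ is a continuum. If $\phi'$ is constant on $C$, then this preimage lies in one element of $\mathcal D$, and $C$ is a point. Hence the fibers of $\phi'$ are totally disconnected.

\para{Step 3: compactness}
Since $Z$ is $G$-invariant, \eqref{diam} holds for $\phi'$ and the new action. Apply Lemma \ref{small} to $\phi'$ and the family of balls of radius $\eta$, and let $\epsilon$ be the resulting constant. Every sufficiently small disc $C$ has $\operatorname{diam}\phi'(C)<\epsilon$. Then $\operatorname{diam}n'(C)\le2\eta$ for all $n\in N$.

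So the maps $n'$ form an equicontinuous group, and its closure $\overline N$ in $\Homeo^+(S)$ is compact. A compact group of homeomorphisms of a closed surface is a Lie group \cite{MZ}. If $\overline N$ were nontrivial, it would contain a nontrivial element of finite order. Such an element acts nontrivially on $H_1(S)$ \cite[Theorem 6.8]{FM}, whereas $\overline N$ acts trivially. Hence $\overline N$ is trivial.\qed

\section{A Rips construction in arithmetic lattices}\label{sec_rips}
In this section, we prove the following proposition. Since Theorem \ref{known} depends on torsion, it is important that $G$ maps onto all of $Q$ and not just onto a subgroup of finite index.

\begin{prop}\label{rips}
Let $Q$ be an infinite, finitely presented, perfect group and let $\tau\in Q$. There are a closed arithmetic hyperbolic manifold $M$, a retract $G$ of $\pi_1(M)$, and an exact sequence
\[
1\to N\to G\to Q\to1
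\]
with the following properties.
\begin{enumerate}
\item The group $\pi_1(M)$ embeds in a finitely generated right-angled Artin group.
\item The group $N$ is finitely generated.
\item For some $r\ge1$, there is $t\in G$ which maps to $\tau^r$ and has growth at most $29^r$ on $N$.
\end{enumerate}
\end{prop}

We use the following theorems about special cube complexes. A hyperbolic group which acts properly and cocompactly on a CAT(0) cube complex is virtually special, and its quasiconvex subgroups are separable \cite{Agol,HW}. The fundamental group of a compact special cube complex embeds in a finitely generated right-angled Artin group \cite{HW}. If this fundamental group is hyperbolic, then each of its quasiconvex subgroups is a retract of a finite index subgroup \cite{HW,Hag}.

\subsection{A complex of octagons}
We follow Wise \cite{Wise}, using octagons in place of pentagons. Write $Q=\langle x_1,\dots,x_p\mid R_1,\dots,R_q\rangle$, where $x_1=\tau$ and the $R_i$ are nonempty reduced words. Take new letters $a_1,\dots,a_m$, and consider the words
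\[
R_i,\qquad x_ia_jx_i^{-1},\qquad x_i^{-1}a_jx_i.
\]
To each such word $u$, of length $\ell$, assign a positive word $w_u$ in the $a_j$ of length $5\ell+14$. We require that no two-letter word occurs twice among the $w_u$. For large $m$ this is possible: the total length needed is linear in $m$, and a de Bruijn word of length $m^2$ has no repeated two-letter subword. Define
\[
G_0=\langle x_i,a_j\mid u=w_u\rangle,\qquad N_0=\langle a_1,\dots,a_m\rangle.
\]
Then $N_0$ is normal, $G_0/N_0=Q$, and $x_1$ has growth at most $29$ on $N_0$.

We metrize the $2$-cell for $u=w_u$ as a row of $\ell+2$ regular right-angled hyperbolic octagons. Each octagon shares a side with the next, and each has one side on a common geodesic. The boundary of the row has $6\ell+14$ sides. We label the middle $\ell$ sides on the geodesic by $u$, and the remaining sides by $w_u$. This makes the presentation complex a complex of octagons with one vertex. Let $\mathcal X$ be its universal cover.

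\begin{lemma}\label{cat}
The link of a vertex of $\mathcal X$ has no embedded cycle of length less than $2\pi$.
\end{lemma}
\begin{proof}
A corner between consecutive letters of $w_u$ has angle at least $\pi/2$, and joins the terminal end of some $a_i$ to the initial end of some $a_j$. These corners form a bipartite graph without multiple edges, so a cycle made of them uses at least four. Every other corner has angle $\pi$ and joins two distinct ends, at least one of which belongs to a letter $x_i$. An embedded cycle through an end of $x_i$ uses two such corners.
\end{proof}

Thus $\mathcal X$ is CAT($-1$), and $G_0$ is a torsion-free hyperbolic group. Edges of $\mathcal X$ are geodesic segments, so $a_1\ne1$ and $N_0$ is infinite. Since $Q$ is also infinite, $G_0$ is non-elementary. Cutting each octagon into eight squares makes $\mathcal X$ a CAT(0) square complex. Hence quasiconvex subgroups of $G_0$ are separable.

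\subsection{Coloring the edges}
The method of this subsection and the next comes from \cite{Kap,DH}.

\begin{lemma}\label{color}
There is a coloring of the edges of $\mathcal X$ by a finite set $I$ such that:
\begin{enumerate}
\item $G_0$ permutes the color classes;
\item distinct edges with a common vertex have distinct colors;
\item the boundary of each octagon alternates between two colors;
\item an edge path colored $i,j,i,j$ with $i\ne j$ lies on the boundary of an octagon.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the equivalence relation generated by identifying edges that are two steps apart on the boundary of an octagon. We call its classes {\it walls}. The {\it carrier} of a wall is the union of the octagons containing its edges.

Starting from one edge of a wall, attach a copy of each octagon containing it. Along each new edge of the wall, attach copies of all the other octagons containing that edge, and continue. This produces a tree of octagons $\mathcal T$ which maps onto the carrier. Each vertex of $\mathcal T$ lies on exactly one wall edge, and its link is a star of radius $\pi/2$. By Lemma \ref{cat}, this star embeds in the corresponding link of $\mathcal X$, and it contains the geodesic between any two of its points at distance less than $\pi$. Hence $\mathcal T\to\mathcal X$ is a local isometry, and so it is an embedding with convex image \cite[II.4.14]{BH}.

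It follows that distinct edges of a wall are disjoint. Moreover, suppose that an edge $e$ joins two distinct edges $e',e''$ of a wall. By convexity, $e$ lies in the carrier, so $e',e,e''$ are consecutive sides of an octagon. Finally, the stabilizer $H$ of a wall acts cocompactly on the carrier. So $H$ is quasiconvex, and hence separable.

Call two distinct walls {\it close} if they have edges which meet or are joined by an edge. There are finitely many $G_0$-orbits of close pairs. By separability, there is a finite index normal subgroup $G_1<G_0$ such that close walls are never in the same $G_1$-orbit. Color each edge by the $G_1$-orbit of its wall. Properties (1), (2) and (3) follow.

In a path as in (4), the first and third edges lie in the same wall. So the first three edges lie on an octagon, and likewise the last three. The two octagons share a corner, so they coincide by Lemma \ref{cat}.
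\end{proof}

\subsection{An arithmetic representation}
Let $k=|I|$. Property (2) of Lemma \ref{color} shows that $k\ge3$. Consider the Coxeter group
\[
W=\langle s_i,\ i\in I\mid s_i^2=(s_is_j)^4=1\text{ for }i\ne j\rangle.
\]
Fix a vertex $v_0\in\mathcal X$. Reading colors along a path from $v_0$ to a vertex $v$ gives an element $\omega(v)\in W$. It is well defined by Lemma \ref{color}(3).

We claim that a geodesic edge path reads a reduced word. By Lemma \ref{color}(4), a braid move $s_is_js_is_j\to s_js_is_js_i$ in this word is realized by pushing the path across an octagon, and the result is another geodesic. By Lemma \ref{color}(2), a geodesic never reads $s_is_i$. The claim follows from Tits' solution of the word problem \cite[Theorem 3.4.2]{Dav}. So the length of $\omega(v)$ is the edge distance from $v_0$ to $v$. If $\bar g$ denotes the permutation of $I$ induced by $g$, then $g\mapsto(\omega(gv_0),\bar g)$ is a homomorphism $G_0\to W\rtimes\Sym(I)$.

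The group $W\rtimes\Sym(I)$ acts on $V=\R^I$ by the Tits representation and by permuting the basis vectors $e_i$. It preserves the lattice $\Z[\sqrt2]^I$ and the bilinear form
\[
\langle e_i,e_i\rangle=2,\qquad\langle e_i,e_j\rangle=-\sqrt2\quad(i\ne j).
\]
The eigenvalues of this form are $2+\sqrt2$, with multiplicity $k-1$, and $2-(k-1)\sqrt2<0$. Their Galois conjugates are positive. Hence the integral orthogonal group of the form acts properly and cocompactly on $\HH^{k-1}$.

The vector $\sum e_i$ defines a point $o\in\HH^{k-1}$ which is fixed by $\Sym(I)$ and lies inside a chamber of $W$. The length of $w\in W$ is the number of mirrors of $W$ separating $o$ from $wo$. The mirrors are orthogonal to integral vectors of norm $2$, and the family of all such hyperplanes is locally finite and invariant under a cocompact group. So this number is at most a constant times $1+d(o,wo)$. Therefore the orbit map $G_0\to\HH^{k-1}$ is a quasi-isometric embedding. In other words, $G_0$ acts faithfully and convex cocompactly.

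Let $V_1\subset V$ be the span of the limit set of $G_0$. It determines a totally geodesic subspace $\HH^d$, $d\ge2$, on which $G_0$ still acts faithfully and convex cocompactly. The infinite normal subgroup $N_0$ has the same limit set as $G_0$. Hence the Zariski closure of $N_0$ in $\mathrm O(V_1)$ contains $\mathrm{SO}(V_1)$; see \cite[Section 4.4]{CG}.

\begin{lemma}\label{field}
The subspace $V_1$ is defined over a totally real number field $F\supset\Q(\sqrt2)$. The form on $V_1$ is definite at every embedding of $F$ other than the identity.
\end{lemma}
\begin{proof}
The representation $V_1$ is absolutely irreducible and unbounded, while $V_1^\perp$ is positive definite. So $V_1\otimes\C$ is an isotypic component of $V\otimes\C$. It is therefore defined over the number field $F$ generated by $\sqrt2$ and the character of $V_1$.

Let $\sigma:F\to\C$ be a non-identity embedding. If $\sigma(\sqrt2)=-\sqrt2$, then $V_1^\sigma$ lies in the complexification of the positive definite space $V^\sigma$. Otherwise $V_1^\sigma$ is a different isotypic component of $V\otimes\C$, and it lies in $V_1^\perp\otimes\C$. In both cases, the eigenvalues of an element of $G_0$ on $V_1^\sigma$ have modulus one. They are also invariant under inversion, so the character of $V_1^\sigma$ is real. Hence $\sigma(F)\subset\R$, and $V_1^\sigma$ is a real subspace of a positive definite space.
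\end{proof}

Let $\mathcal O$ be the ring of integers of $F$, and put $\mathcal L=V_1\cap\mathcal O^I$. Let $\Gamma$ be the group of isometries of $V_1$ which preserve $\mathcal L$ and each sheet of the hyperboloid. By Lemma \ref{field}, $\Gamma$ is a cocompact arithmetic lattice acting on $\HH^d$. It contains $G_0$ as a quasiconvex subgroup. For a prime $\pp$ of $\mathcal O$, let $\Gamma(\pp)$ be the kernel of the action on $\mathcal L/\pp\mathcal L$.

\subsection{Congruence covers}
The next lemma is the argument of Bergeron--Haglund--Wise \cite{BHW}. We include it because we need freedom in the choice of $\pp$.

\begin{lemma}\label{special}
For all but finitely many $\pp$, the group $\Gamma(\pp)$ is the fundamental group of a compact special cube complex.
\end{lemma}
\begin{proof}
There is a family of $F$-rational hyperplanes in $\HH^d$, consisting of finitely many $\Gamma$-orbits, such that $\Gamma$ acts properly and cocompactly on the dual CAT(0) cube complex $\mathcal C$ \cite{BHW,BW}. Choose a $\Gamma$-invariant set $\mathcal E\subset\mathcal L$ which contains exactly two normal vectors $\pm e$ for each of these hyperplanes. Call $e,e'\in\mathcal E$ {\it adjacent} if the corresponding hyperplanes of $\mathcal C$ are dual to edges with a common vertex. This includes the case $e'=\pm e$.

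There are finitely many $\Gamma$-orbits of adjacent pairs. So for all but finitely many $\pp$, the group $\Gamma(\pp)$ is torsion-free and the following hold:
\begin{enumerate}
\item distinct adjacent vectors are distinct modulo $\pp$;
\item the finitely many values of $\langle e,e'\rangle$ on adjacent pairs are distinct modulo $\pp$.
\end{enumerate}
By (1), the hyperplanes of $\mathcal C/\Gamma(\pp)$ are embedded and two-sided, and do not self-osculate. Suppose that the hyperplanes of $e$ and $e'$ cross, and that $e$ is adjacent to $\gamma e'$ for some $\gamma\in\Gamma(\pp)$. By (2), $\langle e,\gamma e'\rangle=\langle e,e'\rangle$. Hence the hyperplanes of $e$ and $\gamma e'$ also cross. Crossing hyperplanes of $\mathcal C$ do not osculate, so the quotient has no inter-osculation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rips}]
We use strong approximation \cite{Wei,Nor} in the following form. Suppose that a finitely generated subgroup of $\Gamma$ has Zariski closure containing $\mathrm{SO}(V_1)$. Then for all but finitely many primes $\pp$ of residue degree one, its image in the finite orthogonal group $\mathrm O(\mathcal L/\pp\mathcal L)$ contains the commutator subgroup.

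Choose such a prime for $N_0$ which also satisfies Lemma \ref{special}. Put
\[
G=G_0\cap\Gamma(\pp),\qquad N=N_0\cap G.
\]
Then $G_0/N_0G$ is abelian. It is also a quotient of the perfect group $Q$, so it is trivial. Thus $G/N=Q$.

The subgroup $N$ has finite index in $N_0$, so it is finitely generated and undistorted in $N_0$. Choose $r\ge1$ with $t=x_1^r\in G$. Then $t$ has growth at most $29^r$ on $N$. Finally, $G$ is quasiconvex in the special group $\Gamma(\pp)$, so it is a retract of a finite index subgroup $\Lambda<\Gamma(\pp)$. We take $M=\HH^d/\Lambda$.
\end{proof}

\section{The proofs of Theorems \ref{bundle}, \ref{subgroup} and \ref{undecidable}}\label{sec_proofs}

\subsection{Non-flat bundles}
\begin{proof}[Proof of Theorem \ref{bundle}]
Since $\Mod(S_g)$ surjects onto $\mathrm{Sp}_{2g}(\Z)$, we can choose $\tau\in\Mod(S_g)$ which is $29$-hyperbolic on homology. Apply Proposition \ref{rips} to $Q=\Mod(S_g)$ and $\tau$. Consider the bundle over $M$ with monodromy
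\[
\pi_1(M)\to G\to\Mod(S_g).
\]
A flat structure would give an action of $G$ on $S_g$ lifting $G\to\Mod(S_g)$. This action preserves no multicurve, and $N$ acts trivially on homology. The element $t$ is $29^r$-hyperbolic on homology. By Theorem \ref{rigid}, we obtain a section of $p_{S_g}$. This contradicts Theorem \ref{known}(1).
\end{proof}

\subsection{Passing to a subsurface}
Let $Y_1$ be the surface of genus $3$ with one boundary component. Let $T_1,\dots,T_6$ be the Dehn twists about a chain of six curves in $Y_1$, and put
\[
\tau_0=T_1T_3T_5(T_2T_4T_6)^{-1}.
\]
By Thurston's construction, $\tau_0$ is pseudo-Anosov both on $Y_1$ and on the capped surface $S_3$. Let $\Omega$ be the intersection matrix of the odd curves with the even curves, which is invertible. Each eigenvalue $\mu$ of $\tau_0$ on homology satisfies $\mu+\mu^{-1}=2+\nu$ for an eigenvalue $\nu>0$ of $\Omega\Omega^{T}$. So $\tau_0$ is $1$-hyperbolic.

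The following lemma is a variant of \cite[Theorem 1.2]{CH}.

\begin{lemma}\label{genus3}
The capping homomorphism $\Mod(Y_1)\to\Mod(S_3)$ does not lift.
\end{lemma}
\begin{proof}
Suppose that it lifts. The twists $T_i$ generate a braid group $B_7$, whose center is generated by $z=(T_1\cdots T_6)^7$. In $\Mod(S_3)$, the element $z$ becomes a hyperelliptic involution. Apply Theorem \ref{rigid} to $B_7$, the central subgroup $\langle z^2\rangle$, the element $\tau_0$ and $\lambda=1$. We obtain a lift of $B_7\to\Mod(S_3)$ in which $z$ acts as an involution.

After a conjugation, this involution is the standard one. So $B_7/\langle z\rangle=\Mod(S_{0,7,1})$ acts on the quotient sphere, preserving the eight branch points. By Birman--Hilden theory \cite[Section 9.4]{FM}, this action is a realization of $\Mod(S_{0,7,1})$. This contradicts Theorem \ref{known}(2).
\end{proof}

Let $Y_2$ be a torus with two boundary components. Let $\theta\in\Mod(Y_2)$ be $T_\alpha T_{\alpha'}T_\beta^{-1}$, where $\alpha,\beta,\alpha'$ is a chain of three curves filling $Y_2$. Then $\theta$ is pseudo-Anosov and has trace $4$ on the homology of the capped torus. In particular, the algebraic intersection number of $\theta^j(\alpha)$ and $\beta$ tends to infinity in absolute value as $|j|\to\infty$.

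Form a closed surface $S=Y_1\cup Y_2\cup Y_3$, where $Y_3$ has one boundary component and $Y_2$ lies between $Y_1$ and $Y_3$.

\begin{prop}\label{obstruction}
Let $G$ be countable, and let $\rho:G\to\Mod(S)$ be the product of three homomorphisms $\rho_i:G\to\Mod(Y_i)$. Assume that:
\begin{enumerate}
\item $\rho_1$ is surjective and its kernel $N$ is finitely generated;
\item some $t\in G$ has growth at most $\lambda$ on $N$, and $\rho_1(t)$ is pseudo-Anosov and $\lambda$-hyperbolic on $H_1(Y_1)$;
\item $\rho_2(n)$ is a nonzero power of $\theta$ for some $n\in N$.
\end{enumerate}
Then $\rho$ does not lift.
\end{prop}
\begin{proof}
Suppose that $\rho$ lifts. Then \eqref{standing} holds for $L=H_1(Y_1;\Z)$, viewed as a quotient of $H_1(S;\Z)$. We use the notation of Section \ref{sec_dec}. The multicurve $\mathcal M$ is invariant under $t$ and $n$, so it can be isotoped off $Y_1$ and off $Y_2$. Hence, up to isotopy, each $P(K)$ either contains or misses $Y_1$, and likewise for $Y_2$. By Lemma \ref{multi}, it misses $Y_1$.

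We claim that some $P(K)$ contains $Y_2$. Suppose not, and let $\xi:S\to\R/\Z$ be a map dual to $\beta$. Then every $K\in\mathcal D$ has an open neighborhood on which $\xi$ lifts to a bounded real function. Apply Lemma \ref{small} to $\phi$ and these neighborhoods. We obtain $\epsilon$ and $C$ such that $\xi$ changes by at most $C$ along any arc whose $\phi$-image has diameter less than $\epsilon$. Cut $\alpha$ into finitely many such arcs. By \eqref{diam}, their images under $n^j$ have the same property. So the algebraic intersection number of $n^j(\alpha)$ and $\beta$ is bounded, contrary to (3). This proves the claim.

Let $K_0\in\mathcal D$ be such that $P(K_0)$ contains $Y_2$. Two disjoint subsurfaces cannot both contain copies of $\alpha$ and $\beta$. So $K_0$ is unique, and hence $G$-invariant. For large $i$, the complement of the neighborhood $\hat P_i$ of $K_0$ has a component $U_i$ isotopic to the interior of $Y_1$. The sets $U_i$ increase, and consecutive ones differ by an annulus. Their union $U$ is a component of $S\setminus K_0$ homeomorphic to the interior of $Y_1$. It is the only component whose homology maps nontrivially to $L$, so it is $G$-invariant.

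Thus $G$ acts on the one-point compactification $\overline U\cong S_3$. The collapsing map $S\to\overline U$ is equivariant, and on fundamental groups it is the quotient by the normal closure of $\pi_1(Y_2\cup Y_3)$. Therefore the action on $\overline U$ lifts the surjection $G\to\Mod(Y_1)\to\Mod(S_3)$. By Theorem \ref{rigid}, the map $\Mod(Y_1)\to\Mod(S_3)$ lifts. This contradicts Lemma \ref{genus3}.
\end{proof}

\subsection{Non-realizable subgroups}
Let $D$ be a finitely presented group with unsolvable word problem; it will matter only for Theorem \ref{undecidable}. Embed the free product $D*\langle s\rangle$ in a finitely presented perfect group $E$; see for example \cite{Bri2}. Let $\tau_1$ be a power of $\tau_0$ which is $29$-hyperbolic on homology. Apply Proposition \ref{rips} to
\[
Q=\Mod(Y_1)\times E,\qquad\tau=(\tau_1,1).
\]
Write $\Lambda=\pi_1(M)$. We define three homomorphisms $\rho_i:\Lambda\to\Mod(Y_i)$.

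\begin{enumerate}
\item Let $\rho_1$ be the composition $\Lambda\to G\to Q\to\Mod(Y_1)$.
\item Right-angled Artin groups are locally indicable, so there is a nonzero homomorphism $\chi:G\to\Z$. It is nonzero on $N$ because $Q$ is perfect. Extend $\chi$ to $\Lambda$ by the retraction, and put $\rho_2(g)=\theta^{\chi(g)}$.
\item Embed $\Lambda$ in a right-angled Artin group $\mathcal A$. By Koberda \cite{Kob}, $\mathcal A$ embeds in the mapping class group of a closed surface, with the generators going to powers of Dehn twists and commuting generators going to twists about disjoint curves. Let $Y_3$ be this surface minus a disc disjoint from the curves, and let $\rho_3$ be the composition $\Lambda\to\mathcal A\to\Mod(Y_3)$.
\end{enumerate}

Both $\rho_2$ and $\rho_3$ lift to homeomorphisms fixing the boundary. For $\rho_2$ this is clear. For $\rho_3$, we support the twists in annuli which are disjoint whenever the curves are.

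Let $g_0$ be the genus of $Y_1\cup Y_2\cup Y_3$. For $g\ge g_0$, add $g-g_0$ handles to $Y_3$ inside a disc disjoint from these annuli. The product of the $\rho_i$ is then a homomorphism
\[
\rho:\Lambda\to\Mod(S_g).
\]
It is injective, because collapsing $Y_1\cup Y_2$ and the new handles recovers Koberda's embedding. Let $G^\circ<G$ be the preimage of $\Mod(Y_1)\times\{1\}$. The kernel of $\rho_1$ on $G^\circ$ is $N$, and $t\in G^\circ$. By Proposition \ref{obstruction},
\begin{equation}\label{bad}
\rho(G^\circ)\text{ is not realizable.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{subgroup}]
For $X=S_g$, the subgroup $\rho(\Lambda)$ works by \eqref{bad}. In general, note that $\rho$ is supported in a compact subsurface $\Sigma$ of genus $g_0$ with one boundary component. Embed $\Sigma$ in $X$ and extend by the identity.

If $X$ has finite genus $g$, then its end compactification is $S_g$, and every homeomorphism of $X$ extends to $S_g$. The composition $\Lambda\to\Mod(X)\to\Mod(S_g)$ is the homomorphism $\rho$ above. It is injective and does not lift, which proves (1).

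For (2), suppose that $\Lambda\to\Mod_c(X)$ lifts to compactly supported homeomorphisms. Since $\Lambda$ is finitely generated, some compact subsurface containing $\Sigma$ supports the lifts of the generators and the isotopies to their standard representatives. Capping its boundary with discs gives a lift of $\rho$ for some $g\ge g_0$, contrary to \eqref{bad}. The same capping shows that $\Lambda\to\Mod_c(X)$ is injective.
\end{proof}

\subsection{Undecidability}
\begin{proof}[Proof of Theorem \ref{undecidable}]
Let $b_1,\dots,b_l$ generate $\Mod(Y_1)$. For a word $w$ in the generators of $D$, define
\[
Q_w=\big\langle(b_1,[w,s]),\ (b_2,[w,s^2]),\ \dots,\ (b_l,[w,s^l])\big\rangle<Q.
\]
Let $G_w$ be the preimage of $Q_w$ in $G$. Fix finitely many generators of $N$. Fix also preimages in $G$ of the $b_i$, of $s$, and of the generators of $D$. By substitution, we can compute from $w$ a finite generating set of $\rho(G_w)$, written as words in the generators of $\Mod(S_g)$.

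If $w=1$ in $D$, then $G_w=G^\circ$. So $\rho(G_w)$ is not realizable, by \eqref{bad}.

If $w\ne1$ in $D$, then the commutators $[w,s^i]$ freely generate a free subgroup of $D*\langle s\rangle$. Hence $Q_w$ is free. The restriction of $\rho_1$ to $G_w$ factors through $Q_w$, so it lifts to homeomorphisms of $Y_1$ fixing the boundary. Combining this lift with those of $\rho_2$ and $\rho_3$ gives a lift of $\rho|_{G_w}$. Since $\rho$ is injective, $\rho(G_w)$ is realizable.

An algorithm deciding realizability would therefore solve the word problem in $D$.
\end{proof}

\end{document}
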